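\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}

\title[Schur multipliers singular along a subspace]{On multilinear Schur multipliers with symbols singular along a subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Schatten class version of the multiplier theorem of Muscalu, Tao and Thiele, for singularities of arbitrary rank and for symbols that need not be of Toeplitz form. We also determine its range of exponents up to the boundary.

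Let $k\geq 1$ and $n\geq 4k$, let $\Gamma\subseteq\R^n$ be a non-degenerate subspace of dimension $k+1$, and let $m$ satisfy the Mikhlin condition relative to $\Gamma$. For finite exponents with $\sum_{i=1}^n 1/p_i=1$ we show that the Schur multiplier
\[
M_m:S_{p_1}\times\dots\times S_{p_{n-1}}\to S_{p_n^\ast}
\]
is bounded if any $k$ cyclically consecutive numbers $1/p_i$ add up to less than $1/2$. If one of these sums exceeds $1/2$, then some such $m$ gives an unbounded multiplier. Both statements also hold for Fourier multipliers on $L^{p_i}(\R,S_{p_i})$. In contrast with the scalar case, the range of exponents therefore depends on the order of the factors.
\end{abstract}

\maketitle

\section{Introduction}

The solution of Koplienko's problem by Potapov, Skripka and Sukochev \cite{PSS} rests on the boundedness of one family of multilinear Schur multipliers on Schatten classes, that of the divided differences. Caspers and Reimann \cite{CR1} reproved the bilinear case by means of harmonic analysis. They split the symbol into linear factors, covered by the H\"ormander--Mikhlin--Schur theorem \cite{CGPT}, and homogeneous Toeplitz factors, covered by transference \cite{CKV} and noncommutative multilinear Calder\'on--Zygmund theory \cite{DLMV1}. In \cite{CR2} they obtained the optimal growth of the constants in every order. They also pointed out there that the multilinear theory lacks general boundedness criteria.

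For scalar functions such a criterion is provided by the theorem of Muscalu, Tao and Thiele \cite{MTT}. It concerns $n$-linear Fourier multiplier forms whose symbol satisfies the Mikhlin condition relative to a non-degenerate subspace of dimension $k$, called the rank. If $k<n/2$, the form is bounded on $L^{p_1}\times\dots\times L^{p_n}$ whenever $1<p_i\leq\infty$ and $\sum 1/p_i=1$. Rank $0$ is the Calder\'on--Zygmund theory used in \cite{CR1}. In positive rank the class of symbols is modulation invariant, and the first example is the bilinear Hilbert transform \cite{LT}.

Much less is known in positive rank for Schatten classes. The closest results are due to Amenta and Uraltsev \cite{AU} and to Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV2}. They treat $n=3$, $k=1$ for functions with values in $S_{p_1},S_{p_2},S_{p_3}$, under the assumption $\sum_i1/\max(p_i,p_i^\ast)>1$. This assumption excludes the H\"older scaling $\sum_i1/p_i=1$, which is the one that occurs in perturbation theory and in transference. We are not aware of an earlier Schatten class estimate in rank $k\geq2$. In this paper we obtain H\"older estimates in every positive rank, and we find a restriction on the exponents that has no scalar counterpart.

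\vspace{0.3cm}

\noindent{\bf Upper bounds.} Let $A_0,\dots,A_{n-1}$ be self-adjoint operators on a finite dimensional Hilbert space $H$, with spectral measures $E_0,\dots,E_{n-1}$. For $m:\R^n\to\mathbb C$ and $x_1,\dots,x_n\in B(H)$ put
\[
\Lambda_m(x_1,\dots,x_n)=\sum_{\lambda\in\R^n}m(\lambda)\Tr\big(E_0(\lambda_0)x_1E_1(\lambda_1)x_2\cdots E_{n-1}(\lambda_{n-1})x_n\big).
\]
This equals $\Tr(M_m(x_1,\dots,x_{n-1})x_n)$, where $M_m$ is the multiple operator integral, or Schur multiplier, with symbol $m$. Indices are read modulo $n$.

We call a subspace $\Gamma\subseteq\R^n$ \emph{non-degenerate of rank $k$} if $\lambda\mapsto(\lambda_v,\dots,\lambda_{v+k})$ is a bijection from $\Gamma$ onto $\R^{k+1}$ for every $v$. For $m\in C^{n+1}(\R^n\setminus\Gamma)$, extended by zero to $\Gamma$, let
\[
\|m\|_\Gamma=\max_{0\leq i\leq n+1}\ \sup_{\lambda\notin\Gamma}\ \dist(\lambda,\Gamma)^i\,|\nabla^im(\lambda)|.
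\]
Throughout, $1<p_1,\dots,p_n<\infty$ satisfy $\sum_i1/p_i=1$, and
\[
\omega_k=\max_v\Big(\frac1{p_{v+1}}+\dots+\frac1{p_{v+k}}\Big).
\]

\begin{theoremx}\label{ThmA}
Let $k\geq1$, $n\geq4k$, and let $\Gamma\subseteq\R^n$ be non-degenerate of rank $k$. If $\omega_k<1/2$, then
\begin{equation}\label{Eqn=Main}
|\Lambda_m(x_1,\dots,x_n)|\leq C\,\|m\|_\Gamma\prod_{i=1}^n\|x_i\|_{p_i},
\end{equation}
where $C$ depends only on $\Gamma$ and $p_1,\dots,p_n$.
\end{theoremx}

The exponents $p_1=\dots=p_n=n$ are always allowed. The symbol is not required to have any translation invariance, homogeneity or algebraic structure.

\vspace{0.3cm}

\noindent{\bf Proof methods.} We place the operators $x_i$ on the edges of a cycle and the variables $\lambda_v$ on its vertices. The proof has three steps.

First we write $m$ as a superposition of Gaussians, each multiplied by two linear forms that vanish on $\Gamma$ and live on complementary arcs of the cycle. The Cauchy--Schwarz inequality then leads to a square function on each arc.

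Next we estimate these square functions by differentiating a Gaussian energy with respect to the scale. This use of telescoping and positivity comes from the work of Kova\v c \cite{Kovac}, Durcik \cite{Durcik}, and Durcik and Thiele \cite{DT} on entangled singular integrals. For recent developments in that circle of ideas see \cite{OAI,THT} on the triangular Hilbert transform, which is treated in \cite{THT} by energies of matrices. In our setting the telescoping identity has error terms without a sign, and these involve square functions that are longer than the original one. The main new point is that the class of walks consisting of two straight runs of length at least $k$ is closed under this procedure. The largest square function $D$ in the class then satisfies an inequality of the form $D\lesssim1+\sqrt D$.

Finally we have to pass from Hilbert--Schmidt estimates to H\"older estimates. We decompose $H$ at each vertex by Cuculescu projections \cite{Cuc} at geometrically spaced heights, as is done for martingales in \cite{Ran}. Here the decompositions at neighbouring vertices are coupled, and the condition $\omega_k<1/2$ is what makes the resulting series converge.

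\vspace{0.3cm}

\noindent{\bf Lower bounds.} The number $1/2$ in Theorem \ref{ThmA} cannot be increased, for any $\Gamma$.

\begin{theoremx}\label{ThmB}
Let $k\geq1$, $n\geq k+2$, and let $\Gamma\subseteq\R^n$ be non-degenerate of rank $k$. If $\omega_k>1/2$, then there is a symbol $m$ with $\|m\|_\Gamma<\infty$ for which \eqref{Eqn=Main} does not hold with any constant independent of $H$ and $A_0,\dots,A_{n-1}$.
\end{theoremx}

By transference we obtain the Schatten-valued form of the Muscalu--Tao--Thiele theorem. Let $\Pi=\{\zeta\in\R^n\mid\sum_i\zeta_i=0\}$, and let $\Gamma'\subseteq\Pi$ be a $k$-dimensional subspace that is a graph over any $k$ cyclically consecutive coordinates. For a function $m$ on $\Pi$ define $\|m\|_{\Gamma'}$ as above.

\begin{theoremx}\label{ThmC}
Let $k\geq1$ and $n\geq4k$. If $\omega_k<1/2$, then
\[
\Big|\int_\Pi m(\zeta)\Tr\big(\widehat f_1(\zeta_1)\cdots\widehat f_n(\zeta_n)\big)\,d\zeta\Big|\leq C\,\|m\|_{\Gamma'}\prod_{i=1}^n\|f_i\|_{L^{p_i}(\R,S_{p_i})}
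\]
for all matrix-valued Schwartz functions $f_i$, where $C$ depends only on $\Gamma'$ and $p_1,\dots,p_n$. If $\omega_k>1/2$, then there is no such constant.
\end{theoremx}

For example, let $n=8$ and $k=2$. The estimate holds for the exponents $(3,18,3,18,\dots,18)$ and fails for $(3,3,18,18,\dots,18)$. In particular it can fail when all exponents are larger than $2$.

Two cases are not decided here: the boundary $\omega_k=1/2$, and upper bounds for $2k\leq n<4k$. The latter include the bilinear Hilbert transform. For $k+2\leq n<2k$ there are no estimates at all, by Theorem \ref{ThmB} and the inequality $\omega_k\geq k/n$.

\vspace{0.3cm}

\noindent{\bf Structure of the paper.} Section \ref{Sect=Prelim} fixes notation. We decompose the symbol in Section \ref{Sect=Symbol} and the operators in Section \ref{Sect=Operators}. The pieces are estimated in Sections \ref{Sect=Single} and \ref{Sect=Square}. Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC} are proved in Sections \ref{Sect=ProofA}, \ref{Sect=Lower} and \ref{Sect=Transference}.

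\section{Preliminaries}\label{Sect=Prelim}

\subsection{General notation}
We write $\|x\|$ for the operator norm, $\|x\|_p$ for the norm of the Schatten class $S_p$, and $s_1(x)\geq s_2(x)\geq\dots$ for the singular values, continued by zeros. We put $p^\ast=p/(p-1)$ and $t_+=\max(t,0)$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\Gamma$ and the exponents. The components of $a\in\R^n$ in $\Gamma$ and $\Gamma^\perp$ are $a^\parallel$ and $a^\perp$. The hypotheses of Theorem \ref{ThmA} are in force until the end of Section \ref{Sect=ProofA}.

\subsection{Arcs and walks}
Consider the cycle with vertex set $\Z/n\Z$, in which the edge $e$ joins the vertices $e-1$ and $e$. We write $x_{e-1,e}=x_e$ and $x_{e,e-1}=x_e^\ast$.

An \emph{arc} $\alpha$ of length $|\alpha|=r\leq n-2$ consists of vertices $v,\dots,v+r$ and the $r$ edges between them. It is \emph{long} if $r\geq k$. We let $\Gamma_\alpha\subseteq\R^\alpha$ be the image of $\Gamma$ under restriction to the vertices of $\alpha$. If $|\alpha|\leq k$, then $\Gamma_\alpha=\R^\alpha$. If $\alpha$ is long, then an element of $\Gamma$ is determined by its restriction. A \emph{cut} is a pair of arcs, each of length at least $2k$, that partition the edges of the cycle.

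A \emph{walk} is a sequence $w=(w_0,\dots,w_r)$ in which consecutive vertices are adjacent. Its reverse is $\bar w$, and $w[i,i']=(w_i,\dots,w_{i'})$. A walk is \emph{straight} if it never changes direction. We put $\Gamma_w=\{(\gamma_{w_0},\dots,\gamma_{w_r})\mid\gamma\in\Gamma\}$. Except for the full cycle $\circ=(0,1,\dots,n-1,0)$, every walk below lies in an arc and has length $O(n)$. The smallest such arc is its \emph{range}.

\subsection{Gaussian measures}
For $T\geq1$ define a measure on $\R^n$ by
\[
d\nu_T(a)=T^{-(n-k-1)}\exp\Big(-\frac{|a^\perp|^2}{T^2-1/2}\Big)\,da.
\]
We usually omit $T$. For a long arc $\alpha$ let $\nu^\alpha$ be the image of $\nu$ in $\R^\alpha$, and for the other arcs let $\nu^\alpha$ be Lebesgue measure. Since $\nu$ is the product of Lebesgue measure on $\Gamma$ and a measure of mass $\approx1$ on $\Gamma^\perp$, we have
\begin{equation}\label{Eqn=Marginal}
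d\nu^\alpha\approx da\qquad\text{if }|\alpha|\leq k.
\end{equation}
Integrating a Gaussian over some of its variables amounts, up to a constant factor, to minimising the quadratic form over these variables. Hence, for every arc, $d\nu^\alpha$ is a constant multiple of $\e^{-\mathfrak r_\alpha(a)}da$, where $\mathfrak r_\alpha$ is a quadratic form with
\begin{equation}\label{Eqn=r}
\mathfrak r_\alpha(a)\approx T^{-2}\dist(a,\Gamma_\alpha)^2.
\end{equation}

\subsection{Cuculescu projections}\label{Sect=Cuc}
Let $\mathcal D_j$ be the set of dyadic intervals of length $2^j$, and let $\mathcal M_{v,j}$ be the commutant of $\{E_v(I)\mid I\in\mathcal D_j\}$. These algebras increase with $j$. For this filtration, Cuculescu's theorem \cite{Cuc} states the following. Given $\rho\geq0$, $c>0$ and $J\in\mathbb N$, there are projections $q_0\geq\dots\geq q_J$ with $q_j\in\mathcal M_{v,j}$ such that
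\[
\|q_jE_v(I)\rho E_v(I)q_j\|\leq c\quad(I\in\mathcal D_j),\qquad\rank(1-q_J)\leq c^{-1}\Tr\rho.
\]

\section{Decomposing the symbol}\label{Sect=Symbol}

In this section we reduce Theorem \ref{ThmA} to an estimate in which $m$ no longer appears.

\begin{lemma}\label{Lem=Cut}
For every $\lambda\notin\Gamma$ there is a cut $(\alpha,\beta)$ with $\lambda|_\alpha\notin\Gamma_\alpha$ and $\lambda|_\beta\notin\Gamma_\beta$.
\end{lemma}
\begin{proof}
If there is no arc of length $2k$ on which $\lambda$ agrees with an element of $\Gamma$, then any cut will do. Otherwise subtract that element and rotate the cycle, so that $\lambda_0=\dots=\lambda_r=0$ and $\lambda_{r+1},\lambda_{n-1}\neq0$ for some $2k\leq r\leq n-2$. Cut at $v=\lfloor r/2\rfloor$ and $v'=v+\lceil n/2\rceil$. Both arcs have length at least $2k$, and $r+1\leq v'\leq n-1$. So each arc contains $k+1$ consecutive zeros of $\lambda$ as well as a vertex where $\lambda$ is non-zero. This is impossible for an element of $\Gamma$.
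\end{proof}

For every cut $(\alpha,\beta)$, let $\xi$ run through a basis of the real linear forms on $\R^\alpha$ that vanish on $\Gamma_\alpha$, and let $\eta$ do the same for $\beta$. Let $\Xi$ be the finite set of all products $\xi\eta$ obtained in this way. By Lemma \ref{Lem=Cut} and homogeneity,
\begin{equation}\label{Eqn=Quartic}
Q(\lambda):=\sum_{\xi\eta\in\Xi}\xi(\lambda)^2\eta(\lambda)^2\approx|\lambda^\perp|^4.
\end{equation}

\begin{lemma}\label{Lem=Gauss}
Let $f\in C^{n+1}(\R^n)$ be supported in $\{|z^\perp|\leq2\}$, with all derivatives of order $0,\dots,n+1$ bounded by $1$. Then
\[
f(z)=\sum_{T=1,2,4,\dots}\int c_T(a)\,\e^{-2|Tz-a|^2}\,d\nu_T(a),\qquad\|c_T\|_\infty\lesssim T^{-k-2}.
\]
\end{lemma}
\begin{proof}
A Littlewood--Paley decomposition gives $\e^{|z^\perp|^2}f(z)=\sum_TF_T(z)$, where $F_T$ has Fourier support in a ball of radius $O(T)$ and $\|F_T\|_\infty\lesssim T^{-n-1}$. Put
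\[
b=1-\frac1{2T^2}\in[\tfrac12,1],\qquad Bz=z^\parallel+bz^\perp,\qquad G(a)=\e^{-2|a^\parallel|^2-2|a^\perp|^2/b}.
\]
Completing the square, we find for bounded $c$ that
\[
\int c(a)\,\e^{-2|Tz-a|^2}d\nu_T(a)=T^{-(n-k-1)}\e^{-|z^\perp|^2}(c\ast G)(TBz).
\]
It remains to solve $c_T\ast G=T^{n-k-1}F_T\circ(TB)^{-1}$. The right hand side is $O(T^{-k-2})$ and has Fourier support in a fixed ball. Convolve it with the inverse Fourier transform of $\chi/\widehat G$, where $\chi\in C_c^\infty$ equals $1$ on that ball. This kernel has $L^1$-norm $O(1)$.
\end{proof}

Let $g(u)=\e^{-u^2}$. For $\ell>0$ and $a\in\R^n$ put
\[
Z_v=A_v/\ell,\qquad g_v=g(Z_v-a_v),\qquad X_{vv'}=g_v\,x_{vv'}\,g_{v'}.
\]
For a walk $w$ and a polynomial $\varphi(z_0,\dots,z_r)$, define $X_w[\varphi]$ linearly in $\varphi$ by
\begin{equation}\label{Eqn=Insert}
X_w[z_0^{i_0}\cdots z_r^{i_r}]=Z_{w_0}^{i_0}X_{w_0w_1}Z_{w_1}^{i_1}\cdots X_{w_{r-1}w_r}Z_{w_r}^{i_r},
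\end{equation}
and let $X_w=X_w[1]$. Sections \ref{Sect=Operators}--\ref{Sect=ProofA} are devoted to the following estimate.

\begin{proposition}\label{Prop=Model}
For $\xi\eta\in\Xi$, $T\geq1$ and $J\in\mathbb N$,
\[
\int_1^{2^J}\!\!\int\big|\Tr X_\circ[\xi\eta]\big|\,d\nu_T(a)\,\frac{d\ell}\ell\lesssim T^4\prod_{e=1}^n\|x_e\|_{p_e}.
\]
\end{proposition}

\begin{proof}[Proof that Proposition \ref{Prop=Model} implies Theorem \ref{ThmA}]
By dilating the $A_v$ and letting $J\to\infty$, the same bound holds for the integral over all $\ell>0$. Assume $\|m\|_\Gamma=1$, and choose $\chi\in C_c^\infty(1,2)$ with $\int\chi(s)\,ds/s=1$. Then
\[
m(\lambda)=\sum_{\xi\eta\in\Xi}\int_0^\infty(\xi\eta f_{\ell})(\lambda/\ell)\,\frac{d\ell}\ell,\qquad f_\ell(z)=m(\ell z)\,\frac{\xi(z)\eta(z)}{Q(z)}\,\chi(|z^\perp|).
\]
By \eqref{Eqn=Quartic}, Lemma \ref{Lem=Gauss} applies to a fixed multiple of $f_\ell$. In the term with index $T$ replace $\ell$ by $T\ell$, which produces a factor $T^{-2}$ from $\xi\eta$. We get
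\[
|\Lambda_m(x_1,\dots,x_n)|\lesssim\sum_{\xi\eta\in\Xi}\ \sum_{T=1,2,4,\dots}T^{-k-4}\int_0^\infty\!\!\int\big|\Tr X_\circ[\xi\eta]\big|\,d\nu_T\,\frac{d\ell}\ell,
\]
and $\sum_TT^{-k}$ converges.
\end{proof}

\section{Decomposing the operators}\label{Sect=Operators}

Fix $\xi\eta$, $T$ and $J$. We may assume that all $x_e$ are non-zero. For integers $t\geq0$ let
\[
\mu_e(t)=\sum_{i\leq4^t}s_i(x_e)^2,\qquad\text{so that}\quad\mu_e(t)\leq\mu_e(t+1)\leq4\mu_e(t).
\]

\begin{lemma}\label{Lem=Flags}
There are projections $P^t_{v,j}\in\mathcal M_{v,j}$, for $t\geq-1$ and $0\leq j\leq J$, which increase in $t$ and in $j$, equal $0$ for $t=-1$ and $1$ for large $t$, and have the following properties for $t\geq0$.
\begin{enumerate}[\rm(a)]
\item $\rank P^t_{v,j}\leq2\cdot4^t$.
\item $A_v$ maps $\ran P^t_{v,j}$ into $\ran P^{t+1}_{v,j}$.
\item If $e$ joins $v$ and $v'$, and $I\in\mathcal D_j$, then
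\begin{align*}
\|E_v(I)(1-P^t_{v,j})x_{vv'}\|^2&\lesssim4^{-t}\mu_e(t),\\
\|E_v(I)(1-P^t_{v,j})x_{vv'}P^s_{v',J}\|^2&\lesssim(t-s)^2\,4^{-t}\mu_e(s),\qquad0\leq s<t.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $t$, at all vertices simultaneously. Fix $v$. For an edge $e$ joining $v$ to $v'$, let $\rho_e$ be the part of $x_{vv'}x_{vv'}^\ast$ belonging to its $4^t$ largest eigenvalues. Then $x_{vv'}x_{vv'}^\ast\leq\rho_e+4^{-t}\mu_e(t)$. Summing over the two edges at $v$, put
\[
\rho=4^t\sum_e\Big(\frac{\rho_e}{\mu_e(t)}+\sum_{0\leq s<t}\frac{x_{vv'}P^s_{v',J}x_{vv'}^\ast}{(t-s)^2\mu_e(s)}\Big).
\]
By (a), $\Tr(x_{vv'}P^s_{v',J}x_{vv'}^\ast)\leq2\mu_e(s)$, so $\Tr\rho\leq9\cdot4^t$. Let $q_j$ be the projections of Section \ref{Sect=Cuc} for $c=9$; if $4^t\geq\dim H$, take $q_j=0$ instead. Let $P^t_{v,j}$ be the projection onto
\[
\ran(1-q_j)+\ran P^{t-1}_{v,j}+A_v\ran P^{t-1}_{v,j}.
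\]
This space increases with $j$, is invariant under $E_v(I)$ for $I\in\mathcal D_j$, and has dimension at most $4^t+4\cdot4^{t-1}$. Property (c) follows from $1-P^t_{v,j}\leq q_j$.
\end{proof}

Put $\pi^s_{v,j}=P^s_{v,j}-P^{s-1}_{v,j}$. For $2^j\leq\ell<2^{j+1}$ we insert $1=\sum_{s\geq0}\pi^s_{v,j}$ on both sides of every $x_e$ in $X_\circ[\xi\eta]$. A term of the resulting sum has two indices $s_v,s_v'$ at each vertex $v$. Let
\[
t_\ast=\max_e\ \min(s_{e-1},s_{e-1}',s_e,s_e'),
\]
and call $v$ a \emph{peak} if $s_v,s_v'>t_\ast$. No two peaks are adjacent. Therefore changing the indices at the peaks, while keeping them above $t_\ast$, affects neither $t_\ast$ nor the set of peaks. We add up all terms that differ only in this way, and call the result a \emph{profile}.

A profile thus assigns to each vertex $v$ two integers $t_v,d_v\geq0$ and two sequences of projections $\pi_{v,j},\pi'_{v,j}$, as follows.
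\begin{itemize}
\item If $v$ is not a peak, then $t_v\leq t_\ast$, and $\pi_{v,j},\pi'_{v,j}$ are $\pi^{t_v}_{v,j},\pi^{t_v+d_v}_{v,j}$ in one of the two orders.
\item If $v$ is a peak, then $t_v=t_\ast$, $d_v=0$ and $\pi_{v,j}=\pi'_{v,j}=1-P^{t_v}_{v,j}$.
\end{itemize}
There are $O(1)$ profiles with given vectors $t$ and $d$. Let $t_e^-$ and $t_e^+$ be the minimum and the maximum of $t_{e-1},t_e$. By construction,
\begin{equation}\label{Eqn=Plateau}
\max_et_e^-=\max_vt_v.
\end{equation}
Set
\begin{equation}\label{Eqn=sigma}
\sigma_e=2^{d_{e-1}+d_e}\,(1+t_e^+-t_e^-)\,2^{-t_e^+}\mu_e(t_e^-)^{1/2},
\end{equation}
and, for $2^j\leq\ell<2^{j+1}$,
\[
Y_{e-1,e}=\sigma_e^{-1}\,g_{e-1}\,\pi'_{e-1,j}\,x_e\,\pi_{e,j}\,g_e,\qquad Y_{e,e-1}=Y_{e-1,e}^\ast.
\]
Define $Y_w[\varphi]$ as in \eqref{Eqn=Insert}. The left hand side of Proposition \ref{Prop=Model} is at most
\begin{equation}\label{Eqn=Profiles}
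\sum_{\text{profiles}}\mathcal I\cdot\prod_e\sigma_e,\qquad\text{where}\quad\mathcal I=\int_1^{2^J}\!\!\int\big|\Tr Y_\circ[\xi\eta]\big|\,d\nu\,\frac{d\ell}\ell.
\end{equation}
We fix a profile until Section \ref{Sect=ProofA}.

\begin{definition}
Let $v,v'$ be adjacent. An operator-valued function $Y(a_v,a_{v'})$ is \emph{normalised} for the step $(v,v')$ if
\[
\|Y\|\lesssim1,\qquad\Big\|\int YY^\ast\,da_{v'}\Big\|\lesssim4^{(t_{v'}-t_v)_+},\qquad\Big\|\int Y^\ast Y\,da_v\Big\|\lesssim4^{(t_v-t_{v'})_+}.
\]
Let $0\leq j<J$ and $2^j\leq\ell\leq2^{j+1}$. A \emph{window} at $v$ is an operator $h(A_v,a_v)$ with $|h(\lambda,a)|\lesssim\e^{-|\lambda/\ell-a|}$. A projection $f\in\mathcal M_{v,j+1}$ is \emph{admissible} at $v$ if $f\leq1-P^{t_v-1}_{v,j}$ and, unless $v$ is a peak, $f\leq P^{t_v+d_v}_{v,J}$.
\end{definition}

\begin{lemma}\label{Lem=Normalised}
Let $e$ join $v$ and $v'$. If $h,h'$ are windows and $f,f'$ are admissible projections at $v,v'$, then $\sigma_e^{-1}hfx_{vv'}f'h'$ is normalised. In particular $Y_{vv'}$ is normalised.
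\end{lemma}
\begin{proof}
We claim that for $I\in\mathcal D_{j+1}$,
\begin{equation}\label{Eqn=Block}
\|E_v(I)fx_{vv'}f'\|^2\lesssim4^{d_{v'}}(1+t_e^+-t_e^-)^2\,4^{-t_v}\mu_e(t_e^-)\leq\sigma_e^2\,4^{(t_{v'}-t_v)_+}.
\end{equation}
Note that $E_v(I)f=fE_v(I)(1-P^{t_v-1}_{v,j})$ and that $I$ is a union of two intervals of $\mathcal D_j$. The first estimate in Lemma \ref{Lem=Flags}(c) therefore bounds the left hand side by $O(4^{-t_v}\mu_e(t_v))$; for $t_v=0$ this bound is trivial. It gives the claim when $t_v\leq t_{v'}+d_{v'}+1$. In the remaining case $v'$ is not a peak, and we use the second estimate in (c) with $t=t_v-1$ and $s=t_{v'}+d_{v'}$.

Summing over $I$, the bound \eqref{Eqn=Block} also holds with $h$ in place of $E_v(I)$. As $\int h'h'^\ast da_{v'}\lesssim1$, we obtain the second inequality of the definition. The third is symmetric. The first holds because one of $(t_{v'}-t_v)_+$ and $(t_v-t_{v'})_+$ is zero.
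\end{proof}

\section{Estimates at a single scale}\label{Sect=Single}

For an arc $\alpha$ with endpoints $v,v'$ define $N(\alpha)$ by
\begin{equation}\label{Eqn=N}
\log_2N(\alpha)=t_v+t_{v'}+\sum_{e\in\alpha}(t_e^+-t_e^-).
\end{equation}
Then $N(\{v\})=4^{t_v}$, and prolonging an arc from an endpoint $v$ to a new vertex $v''$ multiplies $N$ by $4^{(t_{v''}-t_v)_+}\geq1$. Put
\[
N_\ast(\alpha)=\max\{N(\alpha')\mid\alpha'\subseteq\alpha,\ |\alpha'|\leq k\}.
\]
For a walk $w$, the symbols $N_\ast(w)$ and $\nu^w$ refer to its range. A \emph{product along $w$} is an ordered product of normalised functions, one for each step of $w$.

\begin{lemma}\label{Lem=Extend}
Let $F$ be an operator-valued function of $a|_\alpha$, and let $W$ be a product along a walk that starts in the arc $\alpha$. Suppose that $\alpha$ and the range of this walk together form an arc $\beta$. Then
\[
\frac1{N_\ast(\beta)}\int\|FW\|_2^2\,d\nu^\beta\lesssim\frac1{N_\ast(\alpha)}\int\|F\|_2^2\,d\nu^\alpha.
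\]
\end{lemma}
\begin{proof}
By induction it suffices to consider one step $(v,v')$. If $v'\in\alpha$, or if $\alpha$ is long, then $\nu^\alpha$ is the image of $\nu^\beta$ and we use $\|W\|\lesssim1$. Otherwise $|\beta|\leq k$. By \eqref{Eqn=Marginal} we may then integrate first over $a_{v'}$ with respect to Lebesgue measure. This costs a factor $4^{(t_{v'}-t_v)_+}=N_\ast(\beta)/N_\ast(\alpha)$.
\end{proof}

\begin{lemma}\label{Lem=TraceClass}
Let $W,W'$ be products along walks $w,w'$ that start at $v$, and let $\Delta$ be an operator-valued function of $a_v$. If both ranges are long, then
\[
\int|\Tr(W'^\ast\Delta W)|\,d\nu\lesssim\sqrt{N_\ast(w)N_\ast(w')}\ 4^{-t_v}\int\|\Delta\|_1\,da_v.
\]
If the two ranges coincide, long or not, the same holds with $\nu^w$ in place of $\nu$.
\end{lemma}
\begin{proof}
We have $|\Tr(W'^\ast\Delta W)|\leq\||\Delta^\ast|^{1/2}W'\|_2\,\||\Delta|^{1/2}W\|_2$. Apply the Cauchy--Schwarz inequality, and then Lemma \ref{Lem=Extend} with $\alpha=\{v\}$.
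\end{proof}

This already suffices for the profiles with $d\neq0$. Write $|d|=\sum_vd_v$.

\begin{proposition}\label{Prop=OffDiagonal}
If $d\neq0$, then $\mathcal I\lesssim T^2\,8^{-|d|}\sqrt{N_\ast(\alpha)N_\ast(\beta)}$ for some cut $(\alpha,\beta)$.
\end{proposition}
\begin{proof}
As a polynomial in $z-a$, the form $(\xi\eta)(z)$ has coefficients $O(1+|a^\perp|^2)$. Moreover $(1+|a^\perp|^2)\,d\nu_T\lesssim T^2d\nu_{2T}$. At the cost of a factor $T^2$ we may therefore replace $\nu_T$ by $\nu_{2T}$ and $\xi\eta$ by a monomial in $z-a$. Between $x_v$ and $x_{v+1}$ there is then the operator $\pi_{v,j}\phi(Z_v-a_v)\pi'_{v,j}$, where $\phi(u)$ is $\e^{-2u^2}$ times a monomial of degree at most $2$.

Let $c_I$ be the centre of $I$, and put
\begin{equation}\label{Eqn=Step}
h_v=\sum_{I\in\mathcal D_j}\e^{-|c_I/\ell-a_v|}E_v(I),\qquad U=Z_v-\sum_{I\in\mathcal D_j}\frac{c_I}\ell E_v(I).
\end{equation}
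The window $h_v$ commutes with $\mathcal M_{v,j}$, and $\|U\|\leq1$. The operator at $v$ equals
\[
\pi_{v,j}h_v\,\Delta_v\,h_v\pi'_{v,j},\qquad\Delta_v=\pi_{v,j}\,h_v^{-2}\phi(Z_v-a_v)\,\pi'_{v,j}.
\]
Expand $\phi$ around $c_I/\ell-a_v$ and use Cauchy's estimates on a circle of radius $16$. This gives
\[
\Delta_v=\sum_{i\geq0}\sum_{I\in\mathcal D_j}b_{i,I}(a_v)\,E_v(I)\,\pi_{v,j}U^i\pi'_{v,j},\qquad|b_{i,I}(a_v)|\lesssim16^{-i}\e^{-|c_I/\ell-a_v|}.
\]
The operators $\pi_{v,j}U^i\pi'_{v,j}$ lie in $\mathcal M_{v,j}$, and they vanish for $i<d_v$ by Lemma \ref{Lem=Flags}(b). Hence $\|\Delta_v\|\lesssim8^{-d_v}$ for every $v$.

Now choose $v$ with $d_v\geq1$ and write $P_j=P^{t_v}_{v,j}$. One of $\pi_{v,j},\pi'_{v,j}$ lies under $P_j$ and the other under $1-P_j$. So
\[
\|\pi_{v,j}U^i\pi'_{v,j}\|_1\leq\|[P_j,U^i]\|_1\leq i\,2^{-j}\|[P_j,A_v]\|_1.
\]
A projection $q\in\mathcal M_{v,j}$ satisfies $\|[q,A_v]\|_1\leq2^j\rank q$. We apply this to $P_0$ and to the increments $P_j-P_{j-1}$, and obtain
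\[
\int_1^{2^J}\!\!\int\|\Delta_v\|_1\,da_v\frac{d\ell}\ell\lesssim8^{-d_v}\sum_{j<J}2^{-j}\|[P_j,A_v]\|_1\lesssim8^{-d_v}\rank P_J\lesssim8^{-d_v}4^{t_v}.
\]
The functions $\sigma_e^{-1}h_{e-1}\pi'_{e-1,j}x_e\pi_{e,j}h_e$ are normalised by Lemma \ref{Lem=Normalised}. They remain so after multiplication on the left by $8^{d_{e-1}}\Delta_{e-1}$. In this way we absorb all $\Delta_{v'}$ with $v'\neq v$, and we conclude by Lemma \ref{Lem=TraceClass} for a cut that has $v$ as an endpoint.
\end{proof}

\section{Bounding square functions by telescoping}\label{Sect=Square}

In this section $d=0$, so that $\pi_{v,j}=\pi'_{v,j}$. We abbreviate
\[
\int_wF=\int_1^{2^J}\!\!\int F\,d\nu^w\,\frac{d\ell}\ell.
\]
A \emph{double walk} is a concatenation of two straight walks, each of length at least $k$. It is either straight or turns exactly once.

\subsection{The telescoping identity}
We use two kinds of closed walks: $c=\bar ww\bar ww$ with $w$ straight of length $r\geq1$, and $c=w\bar w$ with $w$ a double walk of length $r$. They consist of $L=4$ and $L=2$ \emph{legs}, respectively. The variables on leg $b$ are $z^b=(z^b_0,\dots,z^b_r)$, numbered as in $w$. Under the trace, the two variables at a junction of two legs are equal. Let $\bar z$ be the mean of the $z^b$. Put $\kappa_0=\kappa_r=1$ and $\kappa_i=2$ for $0<i<r$, so that $\kappa_i$ is the number of Gaussian factors at position $i$ of $Y_w$. Then
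\[
\int\exp\Big(-\sum_{b,i}\kappa_i(z_i^b-a_{w_i})^2\Big)\,d\nu^w(a)=C\e^{-\mathfrak q(z^1,\dots,z^L)},
\]
where
\begin{equation}\label{Eqn=q}
\mathfrak q=\mathfrak p(\bar z)+\sum_{b,i}\kappa_i(z_i^b-\bar z_i)^2,\qquad\mathfrak p(z)=\min_a\Big(L\sum_i\kappa_i(z_i-a_{w_i})^2+\mathfrak r(a)\Big).
\end{equation}
Here $\mathfrak r$ is the form \eqref{Eqn=r} for the range of $w$. Thus $\mathfrak p$ is a quadratic form with
\begin{equation}\label{Eqn=p}
T^{-2}\dist(z,\Gamma_w)^2\lesssim\mathfrak p(z)\lesssim\dist(z,\Gamma_w)^2.
\end{equation}
We write $\mathfrak p(z,z')$ for the associated symmetric bilinear form.

\begin{lemma}\label{Lem=Telescope}
In both cases, $\big|\int_w\Tr Y_c[\mathfrak q]\big|\lesssim N_\ast(w)$.
\end{lemma}
\begin{proof}
Let $\mathcal E(\ell)=\int\Tr Y_c\,d\nu^w$. On $(2^j,2^{j+1})$ this is a fixed finite linear combination of the functions $\e^{-\mathfrak q(\lambda/\ell)}$, where $\lambda$ runs over tuples of eigenvalues. Hence
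\[
\ell\,\mathcal E'(\ell)=2\int\Tr Y_c[\mathfrak q]\,d\nu^w.
\]
It remains to bound the jumps of $\mathcal E$ and its values at the two ends of $(1,2^J)$.

Starting from any position, $c$ can be split in two walks whose ranges both equal that of $w$ (if $L=4$), or are both long (if $L=2$, when $c$ consists of four long straight runs). So Lemma \ref{Lem=TraceClass} applies to an operator inserted at any position of $c$.

At $\ell=2^{j+1}$, with $j+1<J$, replace the projections $\pi_{v,j}$ in $Y_c$ by $\pi_{v,j+1}$, one occurrence at a time. Each of the resulting differences contains one factor $\Theta=\pi_{v,j+1}-\pi_{v,j}$ next to $g_v$. The projections $\pi_{v,j}$, $\pi_{v,j+1}$ and $f=\pi_{v,j}\vee\pi_{v,j+1}$ are admissible. Let $h$ be the window \eqref{Eqn=Step} formed with $\mathcal D_{j+1}$. Then
\[
g_v\Theta=\Delta\,hf,\qquad\Delta=g_vh^{-1}\Theta,\qquad\int\|\Delta\|_1\,da_v\lesssim\|\Theta\|_1,
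\]
because $\Theta\in\mathcal M_{v,j+1}$. For $\Theta g_v$ we take adjoints. By Lemmas \ref{Lem=Normalised} and \ref{Lem=TraceClass}, the difference is $O(N_\ast(w)4^{-t_v}\|\Theta\|_1)$. Since the projections $P^t_{v,j}$ increase with $j$, Lemma \ref{Lem=Flags}(a) gives
\[
\sum_j\|\pi_{v,j+1}-\pi_{v,j}\|_1\lesssim4^{t_v}.
\]
Thus the absolute values of the jumps add up to $O(N_\ast(w))$. Finally, $w$ contains a vertex $v$ that is not a peak, and the same argument with $\Theta=f=\pi_{v,j}$ shows that $|\mathcal E(\ell)|\lesssim N_\ast(w)$ for all $\ell$.
\end{proof}

\subsection{Commutators}
For a straight walk $w$ of length $r\geq1$ we call $[Z_{w_r},Y_w^\ast Y_w]$ a \emph{cap} of depth $r$. It arises from the walk $\bar ww$ by inserting the difference of the two end variables. An \emph{extended cap} is a cap multiplied on one side by further factors $Y_{vv'}$ that continue the walk.

\begin{lemma}\label{Lem=Cap}
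Every extended cap $F$, with underlying walk $u$, satisfies $\int_u\|F\|_2^2\lesssim N_\ast(u)$.
\end{lemma}
\begin{proof}
We use induction on the depth $r$. By Lemma \ref{Lem=Extend}, applied to $F$ or to $F^\ast$, it is enough to bound the cap itself. Take $c=\bar ww\bar ww$, so that $Y_c=Y_w^\ast Y_wY_w^\ast Y_w$. Put $\delta^b=z^b-z^{b+1}$, with $b$ modulo $4$.

Legs $1,2$ and legs $3,4$ meet at position $0$. Hence $\delta^1_0=\delta^3_0=0$, and inserting $\delta^1_i$ or $\delta^3_i$ creates a cap of depth $i$ on the corresponding two legs. Similarly $\delta^2_r=\delta^4_r=0$, and $\delta^2_i$ or $\delta^4_i$ creates a cap of depth $r-i$. The vector
\[
\theta=\delta^1+\delta^3=-(\delta^2+\delta^4)
\]
satisfies $\theta_0=\theta_r=0$. Direct computation gives
\begin{align}
\mathfrak p(\bar z)&=\frac14\sum_b\mathfrak p(z^b,z^{b+1})+\frac1{16}\mathfrak p(\theta),\label{Eqn=Alg1}\\
\sum_b(z_i^b-\bar z_i)^2&=\frac34\theta_i^2-\delta^1_i\delta^3_i-\delta^2_i\delta^4_i.\label{Eqn=Alg2}
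\end{align}
We substitute these identities in \eqref{Eqn=q} and sort the contributions to $\Tr Y_c[\mathfrak q]$.

Since $\mathfrak p$ is a sum of squares of real linear forms $\varphi$, the first sum in \eqref{Eqn=Alg1} contributes terms $\|Y_w[\varphi]Y_w^\ast\|_2^2$ and $\|Y_w^\ast Y_w[\varphi]\|_2^2$ with positive coefficients. For $i=r$ and $i=0$, \eqref{Eqn=Alg2} contributes
\[
\|[Z_{w_r},Y_w^\ast Y_w]\|_2^2\qquad\text{and}\qquad\|[Z_{w_0},Y_wY_w^\ast]\|_2^2.
\]
For $i\leq i'$ write $\theta_i\theta_{i'}=-(\delta^1_i+\delta^3_i)(\delta^2_{i'}+\delta^4_{i'})$. What is left of $\mathfrak q$ is then a linear combination, with coefficients $O(1)$, of
\[
\delta^1_i\delta^3_i,\qquad\delta^2_i\delta^4_i,\qquad\delta^b_i\delta^{b'}_{i'}\quad(b\text{ odd},\ b'\text{ even}),\qquad0<i\leq i'<r.
\]
Each of these products creates two caps of depth less than $r$. The two caps have no step of $c$ in common: in the first two cases they lie on different legs, and in the third they share one leg but $i\leq i'$. Each cap also has a leg that the other does not use, and we extend it along the whole of this leg. The remaining factors have operator norm $O(1)$. So the trace is $O(\|F\|_2\|F'\|_2)$, where $F,F'$ are extended caps of depth less than $r$ with the same range as $w$. By induction its integral is $O(N_\ast(w))$. For $r=1$ there are no such terms.

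Lemma \ref{Lem=Telescope} now shows that the sum of the non-negative terms has integral $O(N_\ast(w))$. The squared norm of the cap is one of them.
\end{proof}

\subsection{Double walks}
The following is the central estimate of the paper.

\begin{proposition}\label{Prop=Square}
Let $w$ be a double walk in an arc $\alpha$, and let $\varphi$ be a real linear form of norm at most $1$ that vanishes on $\Gamma_w$. Then
\[
\int_w\|Y_w[\varphi]\|_2^2\lesssim T^4N_\ast(\alpha).
\]
\end{proposition}
\begin{proof}
Write $N=N_\ast(\alpha)$. Let $D$ be the supremum of the left hand side over all double walks in $\alpha$ and all such forms. It is finite, because there are finitely many of these walks, $H$ is finite dimensional and $1\leq\ell\leq2^J$. All ranges in this proof are long, so all integrals may be taken with respect to $\nu$.

Fix $w$ and let $c=w\bar w$. Denote the variables on the two legs by $z,z'$, and put $\delta=z-z'$. Then $\delta_0=\delta_r=0$, and \eqref{Eqn=q} reads
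\[
\mathfrak q=\mathfrak p(z,z')+\frac14\mathfrak p(\delta)+\frac12\sum_i\kappa_i\delta_i^2.
\]
By \eqref{Eqn=p}, for some $c_0\approx1$ the form $\mathfrak p-c_0T^{-2}\varphi^2$ is a sum of squares. Therefore
\[
\Tr Y_c[\mathfrak p(z,z')]\geq c_0T^{-2}\|Y_w[\varphi]\|_2^2.
\]
We claim that
\begin{equation}\label{Eqn=Claim}
\int_w\big|\Tr Y_c[\delta_i\delta_{i'}]\big|\lesssim N+\sqrt{ND},\qquad0<i\leq i'<r.
\end{equation}
Together with Lemma \ref{Lem=Telescope}, this gives $T^{-2}D\lesssim N+\sqrt{ND}$, and hence $D\lesssim T^4N$.

To prove \eqref{Eqn=Claim}, let $w[0,r_1]$ and $w[r_1,r]$ be the two straight runs, so $k\leq r_1\leq r-k$. After reversing $w$ if necessary, we may assume $i\leq r_1$. The factor $\delta_i$ creates a cap that occupies the positions from $0$ to $i$ on both legs. We extend it to position $r_1$ along one leg, which we are free to choose. The result $F$ has long range, and $\int\|F\|_2^2\lesssim N$ by Lemma \ref{Lem=Cap}.

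Call a linear form in $(z,z')$ \emph{good} if it only involves the variables of a sub-walk $u$ of $c$ with the following properties:
\begin{itemize}
\item $u$ has long range;
\item $u$ uses only positions $\geq i$ on one leg, and only positions $\geq r_1$ on the other;
\item the operator $F'$ obtained by inserting the form in $Y_u$ satisfies $\int\|F'\|_2^2\lesssim N+D$.
\end{itemize}
Given a good form $\psi$, we choose $F$ so that it has no step in common with $u$. The other factors of $Y_c$ have norm $O(1)$, so $|\Tr Y_c[\delta_i\psi]|\lesssim\|F\|_2\|F'\|_2$. The integral of this is $O(N+\sqrt{ND})$. It thus suffices to write $\delta_{i'}$ as a linear combination of good forms with coefficients $O(1)$.

\smallskip
\noindent\emph{Case 1: $i'\geq r-k$.} The form $\delta_{i'}$ creates a cap around position $r$. Extend it along one leg back to position $r-k\geq r_1$. Lemma \ref{Lem=Cap} shows that $\delta_{i'}$ is good.

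\smallskip
\noindent\emph{Case 2: $i'<r-k$, and $w[i',r]$ is straight or double.} The vertices $w_{r-k},\dots,w_r$ form an arc of length $k$. By non-degeneracy there is a form
\[
\psi(z)=z_{i'}-\sum_{s=r-k}^r\tau_sz_s,\qquad\tau_s=O(1),
\]
that vanishes on $\Gamma_w$. We have
\[
\delta_{i'}=\psi(z)-\psi(z')+\sum_{s=r-k}^{r-1}\tau_s\delta_s,
\]
and the last sum is covered by Case 1. If $w[i',r]$ is a double walk, let $u$ be this part of the first leg. If not, it is straight, and we let $u$ consist of this part followed by the first $k$ steps of $\bar w$. In both cases $u$ is a double walk in $\alpha$, and $\psi$ vanishes on $\Gamma_u$. So $\int\|Y_u[\psi]\|_2^2\lesssim D$, and $\psi(z)$ is good. Exchanging the legs and taking adjoints, $\psi(z')$ is good as well.

\smallskip
\noindent\emph{Case 3: $w$ turns at $r_1$, and $r_1-k<i'<r_1$.} Let $i''=2r_1-i'$, so that $r_1<i''<r$ and $w_{i''}=w_{i'}$. Then
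\[
\delta_{i'}=(z_{i'}-z_{i''})-(z'_{i'}-z'_{i''})+\delta_{i''}.
\]
The form $z_{i'}-z_{i''}$ creates a cap around position $r_1$ of the first leg. Extending it along that leg to position $r$, we see from Lemma \ref{Lem=Cap} that it is good. The same holds on the second leg, and $\delta_{i''}$ falls under Case 1 or Case 2.

\smallskip
These cases are exhaustive, which proves \eqref{Eqn=Claim}.
\end{proof}

\section{Proof of Theorem \ref{ThmA}}\label{Sect=ProofA}

By Section \ref{Sect=Symbol} it remains to prove Proposition \ref{Prop=Model}, that is, to sum \eqref{Eqn=Profiles}.

\begin{proof}[Proof of Proposition \ref{Prop=Model}]
Suppose first that $d=0$, and let $(\alpha,\beta)$ be the cut that belongs to $\xi\eta$. Traversed in the positive direction, both arcs are double walks, and
\[
\Tr Y_\circ[\xi\eta]=\Tr(Y_\alpha[\xi]\,Y_\beta[\eta]).
\]
We apply the Cauchy--Schwarz inequality and Proposition \ref{Prop=Square}. For $d\neq0$ we use Proposition \ref{Prop=OffDiagonal}. In either case we pass to sub-arcs on which $N_\ast$ is attained, and find two arcs $\alpha,\beta$ of length $k$ without a common edge such that
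\[
\mathcal I\lesssim T^4\,8^{-|d|}\sqrt{N(\alpha)N(\beta)}.
\]

Put $b_e(s)=4^{s/p_e}(4^{-s}\mu_e(s))^{1/2}$. Since $\omega_k<1/2$, we have $p_e>2$. Hardy's inequality in $\ell^{p_e/2}$ therefore gives
\begin{equation}\label{Eqn=Hardy}
\|b_e\|_{\ell^{p_e}}\lesssim\|x_e\|_{p_e}.
\end{equation}
Write $t_v=s+u_v$ with $s=\min_vt_v$, and let $K=\max_vu_v$. By \eqref{Eqn=sigma} and \eqref{Eqn=N},
\begin{equation}\label{Eqn=OneProfile}
\mathcal I\cdot\prod_e\sigma_e\lesssim T^4\,2^{-|d|}\,(1+K)^n\,2^{\Phi}\prod_eb_e(s+u_e^-),
\end{equation}
where
\[
\Phi=\frac{\Psi_\alpha+\Psi_\beta}2-2\Sigma,\qquad\Sigma=\sum_e\frac{u_e^-}{p_e},\qquad\Psi_\alpha=u_v+u_{v'}-\sum_{e\notin\alpha}(u_e^+-u_e^-),
\]
and $v,v'$ are the endpoints of $\alpha$. The number $s$ has dropped out of $\Phi$ because $\sum_e1/p_e=1$.

Let $u_\alpha$ be the minimum of $u$ over the vertices that are not interior to $\alpha$. These vertices form a path from $v'$ to $v$, along which $u$ has variation at least $(u_v-u_\alpha)+(u_{v'}-u_\alpha)$. So $\Psi_\alpha\leq2u_\alpha$, and likewise $\Psi_\beta\leq2u_\beta$. A zero of $u$ cannot be interior to both arcs, so we may assume $u_\beta=0$. Every edge $e\notin\alpha$ has $u_e^-\geq u_\alpha$, whence $\Sigma\geq(1-\omega_k)u_\alpha$. By \eqref{Eqn=Plateau} we also have $\Sigma\geq K/\max_ep_e$. Consequently
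\[
\Phi\leq u_\alpha-2\Sigma\leq-\frac{1-2\omega_k}{1-\omega_k}\,\Sigma\leq-\varepsilon K,\qquad\varepsilon=\frac{1-2\omega_k}{\max_ep_e}>0.
\]

Now sum \eqref{Eqn=OneProfile} over $s$ by H\"older's inequality and \eqref{Eqn=Hardy}, and then over $d$. There are at most $(1+K)^n$ vectors $u$ with maximum $K$. Hence \eqref{Eqn=Profiles} is bounded by a constant times
\[
T^4\sum_{K\geq0}(1+K)^{2n}\,2^{-\varepsilon K}\prod_e\|x_e\|_{p_e}\lesssim T^4\prod_e\|x_e\|_{p_e}.\qedhere
\]
\end{proof}

\begin{remark}
Theorem \ref{ThmA} gives the same bound for the Schur multiplier $M_m$ acting on integral kernels in $S_p(L^2(\R))$, which is the setting of \cite{CR1}. Indeed, let the $x_e$ have finite rank and bounded, compactly supported kernels, and let each $A_v$ be multiplication by $\delta\lfloor\lambda/\delta\rfloor$. The $x_e$ are supported on a finite dimensional subspace that reduces $A_v$, so \eqref{Eqn=Main} applies. As $\delta\to0$, the discretised symbols converge to $m$ boundedly and almost everywhere.
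\end{remark}

\section{Lower bounds and proof of Theorem \ref{ThmB}}\label{Sect=Lower}

Multiplying a constant matrix entrywise by a Hadamard matrix is the standard way to see that the matrix units are not unconditional in $S_p$ for $p\neq2$. We show that a Mikhlin symbol can perform this operation on a product of $k$ consecutive inputs.

\begin{proof}[Proof of Theorem \ref{ThmB}]
After a rotation, $\omega_k=1/p_1+\dots+1/p_k$. Take $\gamma\in\Gamma$ with $\gamma_0=1$ and $\gamma_1=\dots=\gamma_k=0$. Let $\iota\in\R^n$ be the unit vector at the vertex $k$. It vanishes at $n-1\geq k+1$ consecutive vertices, so $\iota\notin\Gamma$. The points
\[
\lambda^{r,s}=r\gamma+4^{-s}\iota,\qquad r,s=1,2,\dots,
\]
satisfy $\dist(\lambda^{r,s},\Gamma)\approx4^{-s}$, and the distance from $\lambda^{r,s}$ to any other of these points is $\gtrsim4^{-s}$. Let $(\varepsilon_{rs})$ be the infinite Walsh matrix of signs, whose upper left $R\times R$ corner has orthogonal rows whenever $R$ is a power of $2$. Put
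\[
m(\lambda)=\sum_{r,s}\varepsilon_{rs}\,\chi\big(4^s(\lambda-\lambda^{r,s})\big),
\]
where $\chi$ is smooth, equals $1$ near $0$ and has sufficiently small support. The summands have disjoint supports, and $\|m\|_\Gamma<\infty$.

On $H=\mathbb C^R$ let $A_k=\operatorname{diag}(4^{-s})_{s\leq R}$, and let $A_v=\gamma_v\operatorname{diag}(r)_{r\leq R}$ for $v\neq k$. Let $x_1=\dots=x_k$ be the projection onto the constant vectors, let $x_{k+1}$ be the unitary with $(s,r)$ entry $R^{-1/2}\varepsilon_{rs}$, and let $x_{k+2}=\dots=x_n=1$. Since $A_v=0$ for $0<v<k$,
\[
\Lambda_m(x_1,\dots,x_n)=\sum_{r,s\leq R}m(\lambda^{r,s})\,R^{-1}R^{-1/2}\varepsilon_{rs}=R^{1/2},\qquad\prod_e\|x_e\|_{p_e}=R^{1-\omega_k}.
\]
The quotient $R^{\omega_k-1/2}$ is unbounded.
\end{proof}

\begin{remark}\label{Rmk=Toeplitz}
If $\mathbf 1=(1,\dots,1)\in\Gamma$, then $\mathbf 1,\gamma,\iota$ are linearly independent, and the points $\lambda^{r,s}$ are separated in the same way modulo $\R\mathbf 1$. We may then take for $\chi$ a bump function on $\R^n/\R\mathbf 1$. The resulting counterexample is of Toeplitz form.
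\end{remark}

\section{Transference and proof of Theorem \ref{ThmC}}\label{Sect=Transference}

The argument is the usual one, see \cite{NR,CKV}. We include it because our symbols are discontinuous. We use $\widehat f(\zeta)=\int f(y)\e^{-2\pi iy\zeta}dy$ and the measure $d\zeta=d\zeta_1\cdots d\zeta_{n-1}$ on $\Pi$.

\begin{proof}[Proof of Theorem \ref{ThmC}]
Define $\partial:\R^n\to\Pi$ by $(\partial\lambda)_e=\lambda_{e-1}-\lambda_e$. Then $\Gamma=\partial^{-1}\Gamma'$ contains $\mathbf 1$ and is non-degenerate of rank $k$, and $\|m\circ\partial\|_\Gamma\approx\|m\|_{\Gamma'}$.

Let $\omega_k<1/2$. By approximation we may assume that each $\widehat f_e$ is smooth with compact support. Let $f_e^L$ be the periodisation of $f_e$ with period $L$. Let $x_e$ be the compression of multiplication by $f_e^L$ to the vector-valued trigonometric polynomials with frequencies $1/L,\dots,R/L$, and let each $A_v$ be the frequency operator on this space. Compression is unital and completely positive, and it multiplies the trace $\int_0^L\Tr$ by $R/L$. By interpolation,
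\[
\|x_e\|_{p_e}\leq(R/L)^{1/p_e}\|f_e^L\|_{L^{p_e}((0,L),S_{p_e})}.
\]
The entries of $x_e$ are $L^{-1}\widehat f_e(\lambda-\lambda')$. Apply Theorem \ref{ThmA} to $m\circ\partial$, multiply by $L/R$ and let $R\to\infty$. This gives
\[
\Big|L^{1-n}\!\!\sum_{\zeta\in\Pi\cap L^{-1}\Z^n}\!\!m(\zeta)\Tr\big(\widehat f_1(\zeta_1)\cdots\widehat f_n(\zeta_n)\big)\Big|\lesssim\|m\|_{\Gamma'}\prod_e\|f_e^L\|_{L^{p_e}((0,L),S_{p_e})}.
\]
On the left is a Riemann sum of a bounded, compactly supported function that is continuous almost everywhere. Letting $L\to\infty$ proves the estimate.

Let $\omega_k>1/2$. Take $A_v$ and $x_e$ as in Section \ref{Sect=Lower}, and write the symbol of Remark \ref{Rmk=Toeplitz} as $m\circ\partial$. Choose a non-zero Schwartz function $\phi\geq0$ with compactly supported Fourier transform, and put
\[
f_e(y)=\phi(\delta y)\,\e^{2\pi iyA_{e-1}}\,x_e\,\e^{-2\pi iyA_e}.
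\]
The function $m$ is constant near each point $\partial\lambda^{r,s}$. For small $\delta$, the integral in Theorem \ref{ThmC} therefore equals $R^{1/2}\delta^{-1}\int\phi^n$. The product of the norms equals $R^{1-\omega_k}\delta^{-1}\prod_e\|\phi\|_{p_e}$. The quotient is again unbounded as $R\to\infty$.
\end{proof}

\begin{thebibliography}{DLMV22}

\bibitem[AmUr20]{AU}
A. Amenta, G. Uraltsev,
\emph{The bilinear Hilbert transform in UMD spaces},
Math. Ann. {\bf 378} (2020), 1129--1221.

\bibitem[CKV23]{CKV}
M. Caspers, A. Krishnaswamy-Usha, G. Vos,
\emph{Multilinear transference of Fourier and Schur multipliers acting on non-commutative $L^p$-spaces},
Canad. J. Math. {\bf 75} (2023), 1986--2006.

\bibitem[CaRe24]{CR1}
M. Caspers, J. Reimann,
\emph{On the best constants of Schur multipliers of second order divided difference functions},
arXiv:2405.00464.

\bibitem[CaRe25]{CR2}
M. Caspers, J. Reimann,
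\emph{On the best constants of Schur multipliers of higher order divided difference functions},
arXiv:2511.06616.

\bibitem[CGPT23]{CGPT}
J.M. Conde-Alonso, A.M. Gonz\'alez-P\'erez, J. Parcet, E. Tablate,
\emph{Schur multipliers in Schatten-von Neumann classes},
Ann. of Math. (2) {\bf 198} (2023), 1229--1260.

\bibitem[Cuc71]{Cuc}
I. Cuculescu,
\emph{Martingales on von Neumann algebras},
J. Multivariate Anal. {\bf 1} (1971), 17--27.

\bibitem[DLMV20]{DLMV1}
F. Di Plinio, K. Li, H. Martikainen, E. Vuorinen,
\emph{Multilinear singular integrals on non-commutative $L^p$ spaces},
Math. Ann. {\bf 378} (2020), 1371--1414.

\bibitem[DLMV22]{DLMV2}
F. Di Plinio, K. Li, H. Martikainen, E. Vuorinen,
\emph{Banach-valued multilinear singular integrals with modulation invariance},
Int. Math. Res. Not. (2022), arXiv:1909.07236.

\bibitem[Dur15]{Durcik}
P. Durcik,
\emph{An $L^4$ estimate for a singular entangled quadrilinear form},
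Math. Res. Lett. {\bf 22} (2015), 1317--1332.

\bibitem[DuTh20]{DT}
P. Durcik, C. Thiele,
\emph{Singular Brascamp-Lieb inequalities with cubical structure},
Bull. Lond. Math. Soc. {\bf 52} (2020), 283--298.

\bibitem[Kov12]{Kovac}
V. Kova\v c,
\emph{Boundedness of the twisted paraproduct},
Rev. Mat. Iberoam. {\bf 28} (2012), 1143--1164.

\bibitem[LaTh97]{LT}
M. Lacey, C. Thiele,
\emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$},
Ann. of Math. (2) {\bf 146} (1997), 693--724.

\bibitem[MTT02]{MTT}
C. Muscalu, T. Tao, C. Thiele,
\emph{Multi-linear operators given by singular multipliers},
J. Amer. Math. Soc. {\bf 15} (2002), 469--496.

\bibitem[NeRi11]{NR}
S. Neuwirth, \'E. Ricard,
\emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group},
Canad. J. Math. {\bf 63} (2011), 1161--1187.

\bibitem[OAI26]{OAI}
OpenAI,
\emph{The maximal triangular Hilbert transform at the symmetric point},
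preprint (2026), github.com/openai/math.

\bibitem[PSS13]{PSS}
D. Potapov, A. Skripka, F. Sukochev,
\emph{Spectral shift function of higher order},
Invent. Math. {\bf 193} (2013), 501--538.

\bibitem[Ran02]{Ran}
N. Randrianantoanina,
\emph{Non-commutative martingale transforms},
J. Funct. Anal. {\bf 194} (2002), 181--212.

\bibitem[THT26]{THT}
\emph{The triangular Hilbert transform: the full H\"older range and maximal truncations},
preprint (2026), arXiv:2612.22040.

\end{thebibliography}
\end{document}
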